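\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{scheme}{Product-state scheme}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\tw}{\tilde w}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Second eigenspace of block shuffles]{Bounded depth of the second eigenspace of block shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}

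\begin{document}

\begin{abstract}
Caputo conjectured that on every weighted hypergraph, the block shuffle has the same spectral gap as a single particle.
This amounts to one inequality for each nontrivial irreducible representation of the symmetric group.
We prove the inequality, on every weighted hypergraph, for all Young diagrams with at least $k_0$ boxes below the first row, where $k_0$ is an absolute constant.
Consequently the spectral gap of any block shuffle is exactly the gap of $k_0$ labelled particles, and outside a degenerate case these particles generate the whole second eigenspace.
The conjecture is thus reduced to finitely many families of diagrams, which we do not settle.
The proof does not use the octopus inequality. It evaluates an eigenvector at the product state of largest overlap and builds a one-particle test function from that state.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
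\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{A lifting construction and a degenerate example}

A \emph{weighted hypergraph} on $V=\{1,\dots,n\}$ is a family $w=(w_B)$ of nonnegative numbers indexed by the \emph{blocks} $B\subseteq V$, $|B|\geq2$.
Place $m$ labelled particles on distinct vertices.
At rate $w_B$, the contents of $B$ are rearranged by a uniformly chosen element of the group $\Sym_B$ of permutations of $B$.
This chain has the positive Laplacian
\[
(A^{(m)}f)(x)=\sum_B w_B\Big(f(x)-\frac{1}{|B|!}\sum_{\sigma\in\Sym_B}f(\sigma x)\Big),
\]
where $x=(x_1,\dots,x_m)$ ranges over tuples of distinct vertices.
Its \emph{spectral gap} $\gamma_m$ is the least eigenvalue of $A^{(m)}$ on functions of mean zero.
For $m=1$ the chain is a random walk, and for $m=n$ it is the \emph{block shuffle}.
When only blocks of size two have positive weight, the block shuffle is the interchange process on a weighted graph.

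\begin{proposition}
\label{prop:lift}
Let $m<n$ and put $f^\uparrow(x_1,\dots,x_{m+1})=f(x_1,\dots,x_m)$.
If $A^{(m)}f=\lambda f$, then $A^{(m+1)}f^\uparrow=\lambda f^\uparrow$.
In particular $\gamma_1\geq\gamma_2\geq\dots\geq\gamma_n$.
\end{proposition}
\begin{proof}
The map $f\mapsto f^\uparrow$ is injective, preserves the mean, and commutes with every permutation of $V$.
\end{proof}

On a graph the sequence $\gamma_m$ is constant, by the theorem of Caputo, Liggett, and Richthammer \cite{CLR}.
Belotserkovskiy and Chen \cite{BC} proved that on a connected graph other than the uniformly weighted $4$-cycle, all second eigenfunctions moreover come from one particle.
Larger blocks allow a different behavior.

\begin{example}
\label{ex:halves}
Let $n\geq4$ be even and split $V$ into halves $V_1,V_2$.
Give weight $1$ to $V_1$, $V_2$, and $V$, and weight $0$ to all other blocks.
The block $V$ alone forces $\gamma_m\geq1$.
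A mean-zero function that records only which half contains each particle has eigenvalue exactly $1$.

For $m\leq n/2$ the functions of these $m$ memberships form a space of dimension $2^m$.
Their conditional expectations given all but one of the particles span a subspace of dimension $2^m-1$.
Hence there is a second eigenfunction of $A^{(m)}$ orthogonal to every function of fewer than $m$ particles.
New second eigenfunctions therefore appear for every $m\leq n/2$.
If the halves are joined by a block of size two and weight $t$, each eigenvalue moves by at most $t$.
\end{example}

So eigenvalues that involve many particles can lie arbitrarily close to $\gamma_1$, and an estimate that loses a constant factor cannot show that they stay above it.
Can they fall below it?
We prove that they cannot, once the number of particles involved exceeds an absolute constant $k_0$.
In particular the sequence $\gamma_m$ is constant from $m=k_0$ on, whatever $n$ and $w$ are.

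\subsection{Known results for hypergraphs}

Caputo's conjecture asserts that $\gamma_n=\gamma_1$ for every weighted hypergraph; see \cite[Conjecture 1.2]{AKP}.
Bristiel and Caputo \cite[Theorem 1.8]{BrC} proved it when $w_B$ depends only on $|B|$.
Alon, Kozma, and Puder \cite{AKP} proved it when every block of positive weight consists of a fixed set and at most two further vertices.
They also treated certain trees of blocks, and blocks of size at least $n-1$.
Their main tools are generalizations of the octopus inequality of \cite{CLR}, two of which Zhu \cite{Zhu} later derived from Pl\"ucker positivity.
Levhari and Puder \cite{LP} showed that the analogous conjecture for generalized symmetric groups is equivalent to Caputo's.
Related questions for unitary groups and for exchange models are studied in \cite{AP,CQS}.

The cases just listed restrict the hypergraph and treat all representations of $\Sym_n$.
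We allow every hypergraph and exclude a bounded number of representations.

\subsection{Finitely many representations}

Kozma and Puder \cite[Conjecture 1.8]{PP} conjectured that finitely many families of irreducible representations control the spectral gap of every symmetric random walk on $\Sym_n$, up to a universal factor.
Our Corollary~\ref{cor:gap} proves this for block shuffles, with no loss of a factor.

The closest estimate for individual representations is due to Alon \cite[Theorem 1.7]{Alon}.
On a weighted graph, he bounds the least eigenvalue of a diagram with $k\leq n/2$ boxes below the first row from below by $ck\gamma_1$.
By Example~\ref{ex:halves}, this gain of order $k$ disappears for large blocks.
Theorem~\ref{thm:main} covers both regimes: a block of size $b$ gains a factor of order $k/b$, and no block loses anything.

\section{Setup and main results}
\label{sec:setup}

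\subsection{Operators on the symmetric group algebra}

For a block $B$, define the orthogonal projections
\[
P_B:=\frac1{|B|!}\sum_{\sigma\in\Sym_B}\sigma,\qquad Q_B:=1-P_B .
\]
The \emph{block shuffle operator} is
\[
L_w:=\sum_B w_BQ_B\in\mathbb{R}[\Sym_n].
\]
An inequality between self-adjoint elements of $\mathbb{R}[\Sym_n]$ is understood to hold in every unitary representation.
Blocks of size two and three are called \emph{edges} and \emph{triples}.
We say that $w$ is \emph{properly connected} if the blocks $B\neq V$ of positive weight form a connected hypergraph on $V$.
The hypergraph of Example~\ref{ex:halves} becomes properly connected only after the halves are joined.

\subsection{Specht modules and depth}

For $\mu\vdash n$, let $S^\mu$ be the Specht module, and let $\lmin(X,S^\mu)$ be the least eigenvalue on it of a self-adjoint $X\in\mathbb{R}[\Sym_n]$.
The \emph{depth} of $\mu$ is $n-\mu_1$, the number of boxes below the first row.
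We need the following consequence of Young's rule.

\begin{proposition}[see {\cite[\S2.11]{Sagan}}]
\label{prop:young}
For $A\subseteq V$, the module $S^\mu$ has a nonzero $\Sym_A$-fixed vector if and only if $|A|\leq\mu_1$.
Equivalently, $S^\mu$ occurs among the functions of $m$ labelled particles if and only if $\mu$ has depth at most $m$.
\end{proposition}

Thus $\gamma_m$ is the minimum of $\lmin(L_w,S^\mu)$ over the diagrams of depth $1,\dots,m$.
We write
\[
\gamma(w):=\gamma_1=\lmin(L_w,S^{(n-1,1)}).
\]
Caputo's conjecture says that $\lmin(L_w,S^\mu)\geq\gamma(w)$ for all $\mu\neq(n)$.

\subsection{Variances and the one-particle gap}

Let $g=(g_x)_{x\in V}$ take values in a Euclidean space.
Write $\bar g_B$ for its mean on $B$ and $\bar g$ for its mean on $V$, and set
\[
\Var_B(g):=\sum_{x\in B}|g_x-\bar g_B|^2=\frac1{|B|}\sum_{\{x,y\}\subseteq B}|g_x-g_y|^2,\qquad \Var(g):=\Var_V(g).
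\]
If $A_1,A_2,\ldots$ are disjoint subsets of $B$, then $\sum_i\Var_{A_i}(g)\leq\Var_B(g)$.
The function $P_Bg$ equals $\bar g_B$ on $B$ and $g$ elsewhere, and
\begin{equation}
\label{eq:pyth}
\Var(g)=\Var_B(g)+\Var(P_Bg).
\end{equation}
Applying the variational formula for $\gamma(w)$ to each coordinate of $g$ gives
\begin{equation}
\label{eq:poincare}
\sum_Bw_B\Var_B(g)\geq\gamma(w)\Var(g).
\end{equation}

\subsection{Main results}

\begin{theorem}[Caputo's inequality beyond a bounded depth]
\label{thm:main}
There are absolute constants $k_0\in\mathbb{N}$ and $c_0>0$ with the following property.
Let $w$ be a weighted hypergraph on $n$ vertices, let $\mu\vdash n$ have depth $k\geq k_0$, and put
\[
w^{(k)}_B:=\max\Big\{1,\frac{c_0k}{|B|}\Big\}\,w_B .
\]
\begin{enumerate}[label=(\alph*),wide]
\item We have $\lmin(L_w,S^\mu)\geq\gamma(w^{(k)})\geq\gamma(w)$.
\item If $w$ is properly connected, then $\lmin(L_w,S^\mu)>\gamma(w^{(k)})$.
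\end{enumerate}
\end{theorem}

The number of diagrams of depth less than $k_0$ is bounded independently of $n$.
Example~\ref{ex:halves} shows that the hypothesis in (b) cannot be dropped.
Here are some consequences.

\begin{corollary}
\label{cor:gap}
For every weighted hypergraph on $n\geq k_0$ vertices, $\gamma_n=\gamma_{k_0}$.
Thus the gap of the block shuffle is an eigenvalue of the matrix $A^{(k_0)}$, which has at most $n^{k_0}$ rows.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}(a), diagrams of depth greater than $k_0$ only contribute eigenvalues that are at least $\gamma_1$, and $\gamma_1\geq\gamma_{k_0}$.
\end{proof}

\begin{corollary}
If $w$ is properly connected, then the second eigenspace of the block shuffle lies in the isotypic components of depth less than $k_0$.
Every second eigenfunction is a sum of functions, each of which depends on the positions of fewer than $k_0$ particles.
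\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{thm:main}(b) and $\gamma_n\leq\gamma(w)$.
By Proposition~\ref{prop:young}, the isotypic components of depth at most $m$ are spanned by the functions of $m$ of the particles.
\end{proof}

\begin{example}[Exclusion with block updates]
With $m\leq n/2$ unlabelled particles, the functions on the state space form the module $\bigoplus_{j=0}^mS^{(n-j,j)}$.
If $w$ is properly connected, Theorem~\ref{thm:main}(b) shows that the second eigenvalue and its multiplicity are the same for all $k_0\leq m\leq n/2$.
\end{example}

\begin{example}[Graphs]
If only edges have positive weight, then $\gamma(w^{(k)})\geq\frac12c_0k\,\gamma(w)$.
Using \cite{CLR} for $k<k_0$, we get $\lmin(L_w,S^\mu)\geq ck\,\gamma(w)$ at every depth $k$, with $c>0$ absolute.
This recovers \cite[Theorem 1.7]{Alon} and removes the restriction $k\leq n/2$.
\end{example}

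\begin{remark}[What is not proved]
Theorem~\ref{thm:main} falls short of Caputo's full conjecture, since it says nothing about the depths $2\leq k<k_0$.
The constant $k_0$ produced by the proof is large.
One step uses compactness, and we give no numerical value.
\end{remark}

\section{The product-state scheme}
\label{sec:scheme}

The induction in \cite{CLR} removes one vertex at a time and works in the Hilbert norm.
We keep all the vertices and change the norm: an eigenvector is regarded as a multilinear form and measured by its largest value on unit vectors.
In this norm, averaging over a block of size at least three is a strict contraction unless the vectors on that block are collinear.
Averaging over an edge is not, so edges are removed first.

Fix $w$, and fix $\mu$ of depth $k\geq k_0$.
Two small absolute constants $\beta,\varepsilon\in(0,1]$ will be chosen in Section~\ref{sec:proof}.
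Set
\[
\kappa:=\beta k,\qquad \kappa_B:=\max\{1,\kappa/|B|\},\qquad c_0:=\beta/30 .
\]
We take $k_0$ so large that $\kappa\geq60$. In particular $n>k\geq60$ and $\kappa_V=1$.

\begin{scheme}
We construct a hypergraph $\tw$, a self-adjoint $T\in\mathbb{R}[\Sym_n]$, real numbers $D_B$, and a nonconstant vector-valued function $g$ on $V$, such that
\begin{align}
\lmin(L_w,S^\mu)&\geq\lmin(L_{\tw},S^\mu)\label{s1}\\
&\geq\lmin(T,S^\mu)\label{s2}\\
&=\sum_{|B|\geq3}\tw_BD_B\label{s3}\\
&\geq\frac1{\Var(g)}\sum_B\kappa_B\tw_B\Var_B(g)\label{s4}\\
&\geq\gamma(w^{(k)}).\label{s5}
\end{align}
\end{scheme}

The steps are as follows.
\begin{itemize}[wide]
\item \textbf{Reduction to a matching.} In $\tw$ the edges are pairwise disjoint, the others having been traded for triples. This gives \eqref{s1} and \eqref{s5}.
\item \textbf{Absorption of the matching.} In $T$ each remaining edge acts only together with a larger block. This gives \eqref{s2}.
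\item \textbf{Evaluation.} Identity \eqref{s3} is the eigenvalue equation of $T$ at an extremal product state.
\item \textbf{Blockwise comparison.} Inequality \eqref{s4} is the main step and occupies Section~\ref{sec:proof}.
\end{itemize}

\subsection{The inequalities \eqref{s1} and \eqref{s5}}

\begin{lemma}
\label{lem:matching}
There is a weighted hypergraph $\tw$, whose edges of positive weight are pairwise disjoint, such that $L_{\tw}\leq L_w$ and
\begin{equation}
\label{eq:boost}
\sum_B\kappa_B\tw_B\Var_B(g)\geq\sum_Bw^{(k)}_B\Var_B(g)\qquad\text{for every }g .
\end{equation}
If $w$ is properly connected, so is $\tw$.
\end{lemma}
\begin{proof}
Consider only edges of positive weight, and write $e'\sim e$ if $|e\cap e'|=1$.
Let $s_e=\sum_{e'\sim e}w_{e'}$, and call $e$ \emph{dominant} if $w_e>s_e$.
Distinct dominant edges are disjoint.
Obtain $\tw$ from $w$ by halving the weight of each dominant edge and deleting the other edges.
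Then, for each deleted $e$ and each $e'\sim e$, add $w_ew_{e'}/(20s_e)$ to the weight of the triple $e\cup e'$.

We have $Q_{e\cup e'}\leq2(Q_e+Q_{e'})$.
Indeed, on the trivial, standard, and sign representations of $\Sym_3$, the least eigenvalue of $Q_e+Q_{e'}$ is $0$, $\frac12$, and $2$.
If a deleted edge $e$ contains $x$, then the total weight of the edges at $x$ is at most $w_e+s_e\leq2s_e$.
Hence the sum of $w_e/s_e$ over the deleted edges at $x$ is at most $2$.
Since an edge has two endpoints,
\[
\sum_{e\text{ deleted}}\ \sum_{e'\sim e}\frac{w_ew_{e'}}{20s_e}\,Q_{e\cup e'}\leq\frac{2(1+4)}{20}\sum_ew_eQ_e=\frac12\sum_ew_eQ_e .
\]
This proves $L_{\tw}\leq L_w$.

For an edge, $w_e^{(k)}=\kappa w_e/60$.
If $e$ is dominant, this is at most $\kappa_e\tw_e=\kappa w_e/4$.
If $e$ is deleted, the weights added on its behalf sum to $w_e/20$, each is multiplied by $\kappa/3$, and $\Var_{e\cup e'}\geq\Var_e$.
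For the original blocks of size at least three, $\kappa_Bw_B\geq w_B^{(k)}$.
These three observations give \eqref{eq:boost}.
Finally, each deleted edge lies in a triple of positive weight, and this triple is not $V$.
\end{proof}

Lemma~\ref{lem:matching} gives \eqref{s1}, and together with \eqref{eq:poincare} for $w^{(k)}$ it gives \eqref{s5}.

\subsection{The inequality \eqref{s2}}
\label{sec:absorb}

We use an elementary fact in the spirit of the theory of two projections \cite{Halmos}.

\begin{lemma}
\label{lem:twoproj}
Let $P,R$ be orthogonal projections and $A=RPR$. Then
\[
(1-A)(1-\varepsilon A)\leq(1-P)+\frac2\varepsilon(1-R).
\]
\end{lemma}
\begin{proof}
Write a vector as $u+u'$ with $Ru=u$ and $Ru'=0$.
Then
\[
\langle(1-P)u,u'\rangle=-\langle(1-R)Pu,u'\rangle,\qquad |(1-R)Pu|^2=\langle u,(A-A^2)u\rangle .
\]
Since $|(1-P)u|^2=\langle u,(1-A)u\rangle$, it follows that
\[
|(1-P)(u+u')|^2\geq\langle u,(1-A)u\rangle-\varepsilon\langle u,(A-A^2)u\rangle-\varepsilon^{-1}|u'|^2 .
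\]
Adding $2\varepsilon^{-1}|u'|^2$ proves the claim, because $Au'=0$ and $\varepsilon\leq1$.
\end{proof}

Let $\mathcal M$ be the set of edges with $\tw_e>0$, and let $\mathcal B$ be the set of larger blocks with $\tw_B>0$.
For $B\in\mathcal B$ put $\partial B:=\{e\in\mathcal M:|e\cap B|=1\}$.
Define
\[
W_e:=\sum_{B\in\mathcal B:\ e\in\partial B}\kappa_B\tw_B,\qquad
\theta_e:=\min\Big\{1,\frac{\kappa\tw_e}{W_e}\Big\},\qquad
p_B:=\frac{\varepsilon\kappa_B}{2\kappa}\leq1,
\]
with $\theta_e=1$ if $W_e=0$.
Call $e$ \emph{strong} if $\theta_e=1$ and \emph{weak} otherwise.

Given $B\in\mathcal B$, let $J\subseteq\partial B$ contain each edge $e$ independently with probability $p_B\theta_e$.
Set
\[
R_J:=\prod_{e\in J}P_e,\qquad A_J:=R_JP_BR_J,\qquad T_B:=\E\big[(1-A_J)(1-\varepsilon A_J)\big],
\]
and $T:=\sum_{B\in\mathcal B}\tw_BT_B$.
The projections $P_e$, $e\in\mathcal M$, commute, so $R_J$ is a projection and $1-R_J\leq\sum_{e\in J}Q_e$.
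Lemma~\ref{lem:twoproj} now yields
\[
T\leq\sum_{B\in\mathcal B}\tw_BQ_B+\sum_{e\in\mathcal M}\frac{\theta_eW_e}{\kappa}Q_e\leq L_{\tw},
\]
which is \eqref{s2}.
Note that $T_B$ acts as the identity on $\ker A_J$ when $J$ is fixed, so none of the weight of $B$ has been given up there.
This is the reason for using a quadratic polynomial in $A_J$.

\subsection{The identity \eqref{s3}}
\label{sec:state}

The group $\Sym_n$ permutes the factors of $(\C^n)^{\otimes n}$.
A \emph{product state} is a tensor $a=\bigotimes_xa_x$ in which every $a_x$ is a unit vector.
Its \emph{profile} is the function $\rho_x:=a_xa_x^*$, with values in the Hermitian matrices equipped with the Hilbert--Schmidt norm.

A linear functional $G$ on $(\C^n)^{\otimes n}$ is the same thing as an $n$-linear form.
Let $\|G\|$ be the maximum of $|G(a)|$ over product states.
Let $\mathcal F_\mu$ be the $S^\mu$-isotypic component of the space of forms.
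It is nonzero, since $(\C^n)^{\otimes n}$ contains the regular representation.
For a tensor $u$ put
\[
\|u\|_*:=\max_{\|G\|\leq1}|G(u)|,\qquad \|u\|_\mu:=\max_{G\in\mathcal F_\mu,\ \|G\|\leq1}|G(u)|\leq\|u\|_* .
\]
The first is the projective tensor norm \cite{Ryan}, so $\|u\otimes u'\|_*\leq\|u\|_*\|u'\|_*$.
Neither quantity increases when a convex combination of permutations is applied to $u$.
By Proposition~\ref{prop:young},
\begin{equation}
\label{eq:vanish}
G(y_1\otimes\dots\otimes y_n)=0\quad\text{if $G\in\mathcal F_\mu$ and more than $n-k$ of the $y_x$ are equal.}
\end{equation}

Choose $F\in\mathcal F_\mu$ with $\|F\|=1$ and $F\circ T=\lmin(T,S^\mu)F$.
Choose a product state $a$ with $F(a)=1$, and let $\rho$ be its profile.
Evaluating the eigenvalue equation at $a$ gives \eqref{s3}, with
\[
D_B:=\re F(T_Ba)\qquad(B\in\mathcal B).
\]
If the factor $a_x$ is replaced by a variable $y$, then $F$ becomes a linear functional of norm at most $1$ that equals $1$ at $a_x$.
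Therefore
\begin{equation}
\label{eq:stationary}
F(a_1\otimes\dots\otimes a_{x-1}\otimes y\otimes a_{x+1}\otimes\dots\otimes a_n)=a_x^*y .
\end{equation}

For any product state, let $v$ be a unit eigenvector for the largest eigenvalue $\tau$ of $\bar\rho$.
Write $a_x=\alpha_xv+q_x$ with $q_x\perp v$.
Since $\tr\bar\rho^2\leq\tau$,
\begin{equation}
\label{eq:excite}
\sum_x|q_x|^2=n(1-\tau)\leq n(1-\tr\bar\rho^2)=\Var(\rho).
\end{equation}
The depth of $\mu$ forces the extremal profile to be spread out.

\begin{lemma}
\label{lem:variance}
The profile of the extremal state $a$ satisfies $K:=\Var(\rho)\geq k$.
\end{lemma}
\begin{proof}
By \eqref{eq:vanish}, the polynomial $f(t)=F\big(\bigotimes_x(t\alpha_xv+q_x)\big)$ has degree at most $n-k$.
It is bounded by $1$ on the unit circle, so Bernstein's inequality gives $|f'(1)|\leq n-k$.
By \eqref{eq:stationary}, $f'(1)=\sum_x|\alpha_x|^2=n\tau$.
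Hence $n(1-\tau)\geq k$, and \eqref{eq:excite} completes the proof.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

It remains to prove \eqref{s4}.
We first bound $D_B$ from below, then construct $g$, and then compare the two for each block.
The argument uses Propositions~\ref{prop:contract}, \ref{prop:displace}, and \ref{prop:return}, which are proved independently in Section~\ref{sec:estimates}.
The first two supply absolute constants $c_1\in(0,1]$ and $C_1\geq1$.
Put
\[
\varepsilon:=\frac{c_1}{216C_1},\qquad c_2:=\frac{c_1}{36},\qquad\delta:=\frac{c_2}{80},
\]
and fix $\beta\in(0,1]$ so small that
\begin{equation}
\label{eq:beta}
\frac{120\beta}{\varepsilon}<c_2,\qquad\exp\Big(-\frac{c_1\varepsilon\delta}{18\beta}\Big)<\frac{\delta}{204}.
\end{equation}
The constant $k_0$ is chosen last.
Since $K\geq k\geq k_0$, we may assume that $K$ exceeds any given absolute constant.

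For $e=\{x,y\}\in\mathcal M$ let $d_e:=|\rho_x-\rho_y|$, so that $d_e^2=2\Var_e(\rho)\leq2$.
For $B\in\mathcal B$ write $b=|B|$ and
\[
Y_B:=\sum_{e\in\partial B}\theta_ed_e^2,\qquad U_B:=\Var_B(\rho)+Y_B,\qquad E_B:=\Var_B(\rho)+p_BY_B .
\]
Since $\Var_B(\rho)\leq b$, $|\partial B|\leq b$, and $p_B\leq1$,
\begin{equation}
\label{eq:UE}
U_B\leq3b,\qquad p_BU_B\leq E_B .
\end{equation}

\subsection{The contribution of one block}

Fix $B\in\mathcal B$.
Let $a'$ be the random product state obtained from $a$ by exchanging the two factors on each $e\in\partial B$, independently with probability $p_B\theta_e/2$.
Let $\rho'$ be its profile, and set
\[
\eta_B:=\E\|P_Ba'\|_\mu .
\]

\begin{lemma}
\label{lem:D}
We have
\[
\eta_B\leq\exp(-c_1E_B/9),\qquad D_B\geq1-3\eta_B,\qquad D_B\geq c_2\min\{1,E_B\}.
\]
\end{lemma}
\begin{proof}
The edges of $\mathcal M$ are disjoint, so the factors $a'_x$, $x\in B$, are independent.
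Put $\nu_x=\E|\rho'_x-\E\rho'_x|^2$.
If $x\in B$ lies on $e\in\partial B$ and $r=p_B\theta_e/2\leq\frac12$, then
\[
\nu_x=r(1-r)d_e^2\geq\tfrac14p_B\theta_ed_e^2,\qquad|\rho_x-\E\rho_x'|^2=r^2d_e^2\leq\nu_x .
\]
At the other vertices of $B$, $\rho'_x=\rho_x$.
Independence gives $\E\Var_B(\rho')=\Var_B(\E\rho')+(1-b^{-1})\sum_{x\in B}\nu_x$, and therefore
\[
E_B\leq2\Var_B(\E\rho')+6\sum_{x\in B}\nu_x\leq9\,\E\Var_B(\rho').
\]
The first assertion follows from Proposition~\ref{prop:contract}.

Let $m_j=\re\E F(A_J^ja)$ for $j=1,2$.
We can sample $a'$ by first choosing $J$ and then exchanging on each edge of $J$ with probability $\frac12$.
Thus $R_Ja=\E[a'\mid J]$.
Moreover $A_J^ja$ is obtained from $P_BR_Ja$ by applying a convex combination of permutations.
Hence $|m_j|\leq\eta_B$, and
\[
D_B=1-(1+\varepsilon)m_1+\varepsilon m_2\geq1-3\eta_B .
\]

For the last assertion, choose $x_0\in B$ with $\rho_{x_0}$ closest to $\bar\rho_B$.
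Then $\sum_{x\in B}|\rho_x-\rho_{x_0}|^2\leq2\Var_B(\rho)$.
The element $A_J^2$ is a convex combination of permutations supported on the union $\Omega$ of $B$ and the edges of $J$, and
\[
\sum_{x\in\Omega}|\rho_x-\rho_{x_0}|^2\leq6\Var_B(\rho)+2\sum_{e\in J}d_e^2 .
\]
The right side has expectation at most $6E_B$.
By Proposition~\ref{prop:displace}, $1-m_2\leq\min\{2,6C_1E_B\}$.
Consequently
\begin{align*}
D_B=(1+\varepsilon)(1-m_1)-\varepsilon(1-m_2)
&\geq1-\exp(-c_1E_B/9)-6C_1\varepsilon\min\{1,E_B\}\\
&\geq\Big(\frac{c_1}{18}-\frac{c_1}{36}\Big)\min\{1,E_B\}.\qedhere
\end{align*}
\end{proof}

\subsection{The test function}

Let $h^0$ be obtained from $\rho$ by averaging on every strong edge.
For $e\in\mathcal M$ let $h^e:=2\sqrt{\theta_e}\,d_e\one_e$, where $\one_e$ is the indicator function of $e$.
Define
\[
h:=\big(h^0,(h^e)_{e\in\mathcal M}\big),\qquad \ell_x:=|h_x-\bar h|,\qquad g:=(h,\ell),
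\]
with the components placed in mutually orthogonal spaces.
The components $h^e$ restore the variance lost in $h^0$, and they put mass outside every block that cuts $e$.
The component $\ell$ ensures that no block other than $V$ carries all the variance of $g$.
Write
\[
Z:=\Var(g),\qquad S_B:=\Var(P_Bg)=Z-\Var_B(g).
\]

\begin{lemma}
\label{lem:g}
The function $g$ has the following properties.
\begin{enumerate}[label=(\roman*),wide]
\item $K\leq\Var(h)\leq Z\leq34K$.
\item $\sum_{e\in\mathcal M}\kappa_e\tw_e\Var_e(g)\leq\sum_{B\in\mathcal B}\kappa_B\tw_BY_B$.
\item For $B\in\mathcal B$, we have $\Var_B(g)+Y_B\leq40U_B$.
\item For $B\in\mathcal B\setminus\{V\}$, we have $S_B\geq2Y_B$, $S_B\geq\frac12\Var(P_B\rho)$, and $S_B\geq b^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|\ell_x-\ell_y|\leq|h_x-h_y|$, every $A\subseteq V$ satisfies $\Var_A(g)\leq2\Var_A(h)$.
We also use that $\sum_{e\in\mathcal M,\,e\subseteq A}d_e^2\leq2\Var_A(\rho)$.

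(i) We have
\[
\Var(h)=K-\frac12\sum_{e\text{ strong}}d_e^2+4\Big(2-\frac4n\Big)\sum_{e\in\mathcal M}\theta_ed_e^2,
\]
which lies between $K$ and $17K$.

(ii) On a strong edge $g$ is constant.
On a weak edge $\Var_e(g)\leq d_e^2$ and $\kappa_e\tw_e\leq\kappa\tw_e=\theta_eW_e$.
So the left side is at most $\sum_e\theta_eW_ed_e^2$, which equals the right side by the definition of $W_e$.

(iii) The difference $h^0-\rho$ has norm $d_e/2$ at both ends of a strong edge $e$ and vanishes elsewhere.
Hence $\Var_B(h^0)\leq4\Var_B(\rho)+\frac12Y_B$.
Also $\Var_B(h^e)\leq4\theta_ed_e^2|e\cap B|$, and these terms sum to at most $16\Var_B(\rho)+4Y_B$.
Thus $\Var_B(g)\leq40\Var_B(\rho)+9Y_B$.

(iv) If $e\in\partial B$, then $\Var(P_B\one_e)=1+b^{-1}-4/n\geq\frac12$.
If $e\cap B=\emptyset$, then $\Var(P_B\one_e)\geq1$.
With $Y'=\sum_{e\cap B=\emptyset}\theta_ed_e^2$, we obtain
\[
S_B\geq\Var(P_Bh^0)+2Y_B+4Y' .
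\]
This proves the first bound.
The part of $\rho-h^0$ carried by edges inside $B$ is annihilated by $P_B$.
Therefore $\Var(P_B\rho)\leq2\Var(P_Bh^0)+Y_B+Y'\leq2S_B$, which is the second bound.

For the third, put $H=\Var(h)=\sum_x\ell_x^2$ and $O=\sum_{x\notin B}\ell_x^2$.
As $H\geq K\geq16$, it suffices to show that $S_B\geq H/(16b^2)$.
We have $S_B\geq\Var(P_Bh)\geq O$, so we may assume that $O<H/(16b^2)$.
Then
\[
\bar\ell_B\geq\frac{\sqrt{H-O}}{b}\geq\frac{3\sqrt H}{4b},\qquad\bar\ell_{V\setminus B}\leq\sqrt O\leq\frac{\sqrt H}{4b}.
\]
It follows that
\[
S_B\geq\Var(P_B\ell)\geq\frac{b(n-b)}{n}\big(\bar\ell_B-\bar\ell_{V\setminus B}\big)^2\geq\frac{H}{8b^2}.\qedhere
\]
\end{proof}

\subsection{The blockwise comparison}

\begin{proposition}
\label{prop:block}
If $k_0$ is large enough, then every $B\in\mathcal B$ satisfies
\begin{equation}
\label{eq:block}
D_B\geq\frac{\kappa_B\big(\Var_B(g)+Y_B\big)}{Z}.
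\end{equation}
The inequality is strict if $B\neq V$ and $U_B>0$.
\end{proposition}
\begin{proof}
If $B=V$, then $\partial B=\emptyset$ and $F\circ P_V=0$, so both sides equal $1$.
Assume that $B\neq V$.
By Lemma~\ref{lem:g}(i) and (iii), the right side of \eqref{eq:block} is at most $40\kappa_BU_B/K$.
Recall that $\kappa\leq\beta K$.
There are three cases.

\underline{The case $E_B\leq1$:}
By \eqref{eq:UE}, $\kappa_BU_B\leq2\kappa E_B/\varepsilon$.
So the right side is at most $80\beta E_B/\varepsilon$, whereas $D_B\geq c_2E_B$ by Lemma~\ref{lem:D}.
Now \eqref{eq:beta} gives \eqref{eq:block}, strictly if $U_B>0$.

\underline{The case $E_B>1$, with $\kappa_B>1$ or $U_B\leq\delta K$:}
Here $D_B\geq c_2$.
If $\kappa_B>1$, then $\kappa_BU_B\leq3\kappa$ by \eqref{eq:UE}, and the right side is at most $120\beta<c_2$.
Otherwise $\kappa_B=1$, and the right side is at most $40\delta<c_2$.

\underline{The case $\kappa_B=1$ and $U_B>\delta K$:}
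By Lemma~\ref{lem:g}(iv), the right side is
\[
1-\frac{S_B-Y_B}{Z}\leq1-\frac{S_B}{2Z}.
\]
Since $D_B\geq1-3\eta_B$ and $Z\leq34K$, it is enough to prove
\begin{equation}
\label{eq:goal}
\eta_B<\frac{S_B}{204K}.
\end{equation}

Suppose first that $Y_B\geq\delta K/2$.
Then $S_B\geq\delta K$ and $E_B\geq p_BU_B\geq\varepsilon\delta/(2\beta)$.
So \eqref{eq:goal} follows from Lemma~\ref{lem:D} and \eqref{eq:beta}.

Suppose next that $Y_B<\delta K/2$ and $S_B\geq1$.
Then $E_B\geq\Var_B(\rho)>\delta K/2$, so $\eta_B\leq\exp(-c_1\delta K/18)$.
This gives \eqref{eq:goal} for large $K$.

There remains the possibility that $S_B<1$, in which $B$ carries almost all the variance.
Let $X$ be the sum of $d_e^2$ over the edges exchanged in forming $a'$.
It is a sum of independent variables with values in $[0,2]$, and $\E X\leq Y_B/2\leq S_B/4$.
Hence $\E X^2\leq(\E X)^2+2\E X\leq S_B$.
Put $s=\Var(P_B\rho')$.
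Since $\sum_x|\rho'_x-\rho_x|^2=2X$, Lemma~\ref{lem:g}(iv) gives $s\leq4S_B+4X$.
Therefore
\[
\E s\leq5S_B,\qquad \mathbb{P}(s>K/2)\leq\mathbb{P}(X\geq K/16)\leq\frac{256S_B}{K^2}.
\]
The profile $\rho'$ is a rearrangement of $\rho$, so $\Var(\rho')=K\geq k$.
Apply Proposition~\ref{prop:return} when $s\leq K/2$, and the bound $\|P_Ba'\|_\mu\leq1$ otherwise.
As $b^{-2}\leq S_B$, we find
\[
\eta_B\leq\Big(18\exp(-c_1K/4)+\frac{256}{K^2}\Big)S_B .
\]
Since $S_B>0$, this proves \eqref{eq:goal} for large $K$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiply \eqref{eq:block} by $\tw_B$ and sum over $B\in\mathcal B$.
By Lemma~\ref{lem:g}(ii), the result implies \eqref{s4}.
The other lines of the scheme were proved in Section~\ref{sec:scheme}, and $\gamma(w^{(k)})\geq\gamma(w)$ because $w^{(k)}\geq w$.
This proves (a).

For (b), the hypergraph $\tw$ is properly connected by Lemma~\ref{lem:matching}.
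Suppose that $U_B=0$ for every $B\in\mathcal B\setminus\{V\}$.
Then $\rho$ is constant on each of these blocks.
It is also constant on each edge of $\mathcal M$ that meets one of them, because $\theta_e>0$.
The edges of $\mathcal M$ are disjoint, so by connectedness every one of them meets such a block.
Hence $\rho$ is constant on $V$, contrary to Lemma~\ref{lem:variance}.
So \eqref{eq:block} is strict for some $B\in\mathcal B$, and \eqref{s4} is strict.
\end{proof}

\section{Averages of product states}
\label{sec:estimates}

This section proves the three estimates used above.
They involve neither the weights nor the constants $\beta$ and $\varepsilon$.

\subsection{Contraction on a block}

The symmetric bilinear form $y_1z_2+y_2z_1$ on $\C^2$ attains its norm at a pair of orthogonal vectors.
This is why edges had to be removed.
Nothing of the kind happens in higher degree.

\begin{proposition}[Carando and Rodr\'iguez; the complex case of {\cite[Theorem 1.1]{CR}}]
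\label{prop:CR}
If a nonzero symmetric $j$-linear form on a complex Hilbert space, $j\geq3$, attains its norm at unit vectors $a_1,\dots,a_j$, then these vectors are collinear.
\end{proposition}

We need a quadratic version for $j=3$.

\begin{lemma}
\label{lem:triple}
There is an absolute constant $c\in(0,\frac13]$ such that every product state $a=a_1\otimes a_2\otimes a_3$, with profile $\rho$, satisfies
\[
\|P_{\{1,2,3\}}a\|_*\leq1-c\Var(\rho).
\]
\end{lemma}
\begin{proof}
We must bound $|G(a_1,a_2,a_3)|$ for symmetric trilinear forms $G$ with $\|G\|\leq1$.
Restricting to the span of the $a_i$, we may work in $\C^3$.
For fixed $t>0$, Proposition~\ref{prop:CR} and compactness bound this quantity away from $1$ on the set where $\Var(\rho)\geq t$.
As $\Var(\rho)\leq3$, it suffices to treat small values of $\Var(\rho)$.

Write $a_i=\alpha_iv+q_i$ as in \eqref{eq:excite}, with phases chosen so that $\alpha_i>0$.
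Put $z_i=q_i/\alpha_i$ and $s=\sum_i|z_i|^2$.
By \eqref{eq:excite}, $s$ is small.
Since $v$ is an eigenvector of $\bar\rho$, we have $\sum_i\alpha_i^2z_i=0$, and so $|\sum_iz_i|\leq s^{3/2}$.
Expanding,
\[
G(v+z_1,v+z_2,v+z_3)=G(v,v,v)-\frac12\sum_iG(v,z_i,z_i)+O(s^{3/2}).
\]
The main term is the average of $G(y,y,y)$ over the six vectors $y=v\pm\sqrt{-1}\,z_i/\sqrt2$.
Its modulus is therefore at most
\[
\frac13\sum_i\Big(1+\frac{|z_i|^2}2\Big)^{3/2}=1+\frac s4+O(s^2).
\]
On the other hand $\alpha_1\alpha_2\alpha_3=1-s/2+O(s^2)$.
Thus $|G(a_1,a_2,a_3)|\leq1-s/4+O(s^{3/2})$, with absolute implied constants.
Finally, $\Var(\rho)\leq\sum_i|\rho_i-vv^*|^2\leq2s$.
\end{proof}

\begin{proposition}[Contraction]
\label{prop:contract}
There is an absolute constant $c_1\in(0,1]$ with the following property.
Let $|B|\geq3$, and let $a$ be a random product state whose factors $a_x$, $x\in B$, are independent.
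Then its profile $\rho$ satisfies
\[
\E\|P_Ba\|_*\leq\exp\big(-c_1\E\Var_B(\rho)\big).
\]
\end{proposition}
\begin{proof}
Let $b=|B|$.
The average of $\Var_A(\rho)$ over the triples $A\subseteq B$ is $2\Var_B(\rho)/(b-1)$, and $2\lfloor b/3\rfloor/(b-1)\geq\frac12$.
Hence there are fixed disjoint triples $A_1,\dots,A_{\lfloor b/3\rfloor}\subseteq B$ with
\[
\sum_i\E\Var_{A_i}(\rho)\geq\frac12\E\Var_B(\rho).
\]
Since $P_B=P_B\prod_iP_{A_i}$, Lemma~\ref{lem:triple} gives $\|P_Ba\|_*\leq\prod_i(1-c\Var_{A_i}(\rho))$.
The factors are independent, so we may take $c_1=c/2$.
\end{proof}

\subsection{Rearranging an extremal state}

\begin{proposition}[Displacement]
\label{prop:displace}
There is an absolute constant $C_1\geq1$ with the following property.
Let $\|F\|=F(a)=1$ for a product state $a$ with profile $\rho$.
If $\Omega\subseteq V$, $\sigma\in\Sym_\Omega$, and $x_0\in V$, then
\[
|1-F(\sigma a)|\leq C_1\sum_{x\in\Omega}|\rho_x-\rho_{x_0}|^2 .
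\]
\end{proposition}
\begin{proof}
Multiplying the $a_x$ by phases, and $F$ by the inverse of their product, we may assume that $a_{x_0}^*a_x\geq0$ for all $x$.
Then $|a_x-a_{x_0}|\leq|\rho_x-\rho_{x_0}|$.
So it suffices to bound $|1-F(\sigma a)|$ by a multiple of $s=\sum_{x\in\Omega}|a_x-a_{x_0}|^2$, and we may assume that $0<s\leq\frac14$.

Let $y_x=a_{\sigma^{-1}x}-a_x$.
These vectors vanish off $\Omega$, they sum to zero, and $\sum_x|y_x|^2\leq4s$.
The polynomial $f(t)=F\big(\bigotimes_x(a_x+ty_x)\big)$ has $f(0)=1$ and $f(1)=F(\sigma a)$.
By \eqref{eq:stationary},
\[
f'(0)=\sum_xa_x^*y_x=\sum_{x\in\Omega}(a_x-a_{x_0})^*y_x,
\]
so $|f'(0)|\leq2s$.
Moreover
\[
|f(t)|\leq\prod_x|a_x+ty_x|\leq\exp\big(2s|t|+2s|t|^2\big),
\]
which is at most $\ee^3$ on the circle $|t|=s^{-1/2}$.
By Cauchy's estimate, the coefficient of $t^j$ has modulus at most $\ee^3s^{j/2}$.
Summing over $j\geq2$ gives $|f(1)-1|\leq(2+2\ee^3)s$.
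\end{proof}

\subsection{A block that carries almost all the variance}

The bound in Proposition~\ref{prop:contract} does not improve as $|B|$ grows, whereas the margin $S_B$ in \eqref{eq:goal} can tend to zero.
To close this gap we use the depth of $\mu$ a second time.

\begin{lemma}
\label{lem:return}
There is an absolute constant $C$ with the following property.
Let $a$ be a product state with profile $\rho$, and let $B$ be a block of size $b$.
Put $K=\Var(\rho)$ and $\nu=\Var(P_B\rho)+K^2/b$.
If $K\geq1$ and $\mu$ has depth $k$, then
\[
\|P_Ba\|_\mu\leq3(C\nu)^{k/2}.
\]
\end{lemma}
\begin{proof}
Write $a_x=\alpha_xv+q_x$ as in \eqref{eq:excite}, so that $\sum_x|q_x|^2\leq K$.
Fix $G\in\mathcal F_\mu$ with $\|G\|\leq1$, and consider the polynomial
\[
f(t):=G\Big(P_B\bigotimes_x(\alpha_xv+tq_x)\Big).
\]
By \eqref{eq:vanish}, it vanishes to order at least $k$ at $t=0$.
We will show that it stays bounded on a circle of radius comparable to $\nu^{-1/2}$.

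\emph{Step 1: two sums.}
We have $|\bar\rho-vv^*|^2\leq2(1-\tau)^2\leq2K^2/n^2$.
Hence
\[
\sum_x|(P_B\rho)_x-vv^*|^2=\Var(P_B\rho)+n|\bar\rho-vv^*|^2\leq2\nu .
\]
A vertex $x\notin B$ contributes $2|q_x|^2$ to the left side.
The off-diagonal blocks of $\bar\rho_B$, relative to $\C v\oplus v^\perp$, contribute $2b^{-1}|\sum_{x\in B}\bar\alpha_xq_x|^2$.
Therefore
\begin{equation}
\label{eq:sums}
\sum_{x\notin B}|q_x|^2\leq\nu,\qquad\Big|\sum_{x\in B}\bar\alpha_xq_x\Big|^2\leq b\nu .
\end{equation}

\emph{Step 2: the factors in $B$.}
Work with formal series in the symmetric algebra of $v^\perp$.
For a homogeneous element $\Pi$ of degree $j$, let $\|\Pi\|$ be the infimum of $\sum_i|\xi_{i1}|\cdots|\xi_{ij}|$ over all representations $\Pi=\sum_i\xi_{i1}\cdots\xi_{ij}$; in degree zero it is the absolute value.
For a series with homogeneous parts $\Pi_j$ and for $r>0$, put $\|\sum_j\Pi_j\|_r=\sum_jr^j\|\Pi_j\|$.
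This quantity is submultiplicative.

From now on let $\Pi_j$ be the part of degree $j$ of $\prod_{x\in B}(\alpha_x+q_x)$.
We claim that
\begin{equation}
\label{eq:Pi}
\|\Pi_j\|\leq\ee^{8j}(b\nu/j)^{j/2}\qquad(j\geq1).
\end{equation}
Let $B_1=\{x\in B:|q_x|^2\leq\frac12\}$, so that $|B\setminus B_1|\leq2K$.
For $x\in B_1$ put $z_x=q_x/\alpha_x$.
Then $\sum_{x\in B_1}|z_x|^2\leq2K$, and $|z_x-\bar\alpha_xq_x|=|z_x||q_x|^2\leq|q_x|^2$.
By \eqref{eq:sums} and $K\leq\sqrt{b\nu}$, the vector $z=\sum_{x\in B_1}z_x$ satisfies
\[
|z|\leq\sqrt{b\nu}+3K\leq4\sqrt{b\nu}.
\]
For $\xi\in v^\perp$ and $y=r|\xi|$,
\[
\|(1+\xi)\exp(-\xi)\|_r\leq1+\sum_{i\geq2}\frac{(i-1)y^i}{i!}=1+\int_0^yu\,\ee^u\,du\leq\exp(y^2),
\]
because $\ee^u\leq2\exp(u^2)$.
Now factor
\[
\prod_{x\in B_1}(1+z_x)=\exp(z)\prod_{x\in B_1}(1+z_x)\exp(-z_x).
\]
Each vertex of $B\setminus B_1$ contributes a factor of size at most $1+r$.
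Since $K\leq\sqrt{b\nu}\leq b\nu$, we obtain
\[
r^j\|\Pi_j\|\leq\exp\big(2Kr+r|z|+2Kr^2\big)\leq\exp\big(6r\sqrt{b\nu}+2r^2b\nu\big).
\]
The choice $r=\sqrt{j/(b\nu)}$ proves \eqref{eq:Pi}.

\emph{Step 3: the form $G$.}
Fix $t\neq0$.
For $\xi\in v^\perp$, let $\phi(\xi)$ be the value of $G$ on the tensor whose factors are $v+t\xi$ for $x\in B$ and $\alpha_xv+tq_x$ for $x\notin B$.
By \eqref{eq:sums},
\[
|\phi(\xi)|\leq\exp\big(\tfrac12|t|^2(b|\xi|^2+\nu)\big).
\]
Let $\phi_j$ be the symmetric $j$-linear form associated with the part of $\phi$ of degree $j$.
Apply Cauchy's estimate on the sphere $|\xi|^2=j/(b|t|^2)$, and then the polarization inequality, whose constant is $j^j/j!\leq\ee^j$.
This gives
\begin{equation}
\label{eq:phi}
\|\phi_j\|\leq\exp\big(\tfrac12|t|^2\nu\big)\,\ee^{j}\big(\ee\,b|t|^2/j\big)^{j/2}\qquad(j\geq1).
\end{equation}

The form $G\circ P_B$ is symmetric in the factors indexed by $B$.
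If $j$ of these factors are $t\xi_1,\dots,t\xi_j$, the rest of them are $v$, and the factors outside $B$ are as above, then its value is $\binom bj^{-1}\phi_j(\xi_1,\dots,\xi_j)$.
Expanding the definition of $f$, we get
\[
f(t)=\sum_{j=0}^b\binom bj^{-1}\phi_j(\Pi_j).
\]
By \eqref{eq:Pi}, \eqref{eq:phi}, and $\binom bj\geq(b/j)^j$,
\[
|f(t)|\leq\exp\big(\tfrac12|t|^2\nu\big)\sum_{j\geq0}\big(\ee^{19}|t|^2\nu\big)^{j/2}.
\]

Let $C=4\ee^{19}$.
On the circle $|t|^2=1/(C\nu)$, the last bound is at most $3$.
If $C\nu\leq1$, the maximum principle applied to $f(t)/t^k$ gives $|f(1)|\leq3(C\nu)^{k/2}$.
If $C\nu>1$, the same bound follows from $|f(1)|\leq1$.
\end{proof}

\begin{proposition}[Small return]
\label{prop:return}
Let $\mu$ have depth $k$, larger than a suitable absolute constant.
Let $a$ be a product state with profile $\rho$, and let $B$ be a block of size $b\geq3$.
Suppose that $K=\Var(\rho)\geq k$ and $s=\Var(P_B\rho)\leq K/2$.
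Then
\[
\|P_Ba\|_\mu\leq3\exp(-c_1K/4)\,(s+b^{-2}).
\]
\end{proposition}
\begin{proof}
Put $\omega=s+b^{-2}$.
By \eqref{eq:pyth}, $\Var_B(\rho)\geq K/2$, so Proposition~\ref{prop:contract} gives $\|P_Ba\|_\mu\leq\exp(-c_1K/2)$.
This settles the case $\omega\geq\exp(-c_1K/4)$.

Suppose that $\omega<\exp(-c_1K/4)$.
In the notation of Lemma~\ref{lem:return}, $C\nu\leq2CK^2\sqrt\omega$, which is at most $\omega^{1/4}$ when $K$ is large.
For $k\geq16$, that lemma yields
\[
\|P_Ba\|_\mu\leq3\omega^{k/8}\leq3\omega^2\leq3\exp(-c_1K/4)\,\omega .\qedhere
\]
\end{proof}

\end{document}
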